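\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[left=1.8cm,right=1.8cm,top=3cm,bottom=3cm,a4paper]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\MSpin}{\mathrm{MSpin}}
\newcommand{\Bt}{\mathrm{Bt}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\EG}{\underline{E}\Gamma}
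\newcommand{\calw}{\mathcal{W}}
\newcommand{\caly}{\mathcal{Y}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Hom}{Hom}

\title{The Gromov--Lawson--Rosenberg Conjecture in large dimensions for groups with arbitrary torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Unstable Gromov--Lawson--Rosenberg Conjecture holds in all sufficiently large dimensions for every finite group. More generally, we prove this for every group which has a finite classifying space for proper actions and an injective real assembly map. Examples include all arithmetic groups, hyperbolic groups and mapping class groups. No assumption is made on the finite subgroups, and the main new construction is at the prime $2$. We also show that every closed oriented totally non-spin manifold with one of these fundamental groups admits positive scalar curvature once its dimension is large.
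\end{abstract}

\section{Introduction}
One of the main reasons to study the $K$-theory of the real reduced $C^\ast$-algebra of a group $\Gamma$ comes from positive scalar curvature (psc). A closed spin $n$-manifold $M$ with fundamental group $\Gamma$ has an index $\alpha(M)\in KO_n(C^\ast_r(\Gamma))$, which vanishes if $M$ admits a psc metric \cite{Ros86}. The converse is the following well known conjecture.

\begin{conjecture}[The Unstable GLR Conjecture]
A closed connected spin manifold $M$ of dimension $n\geq5$ with fundamental group $\Gamma$ admits a psc metric if and only if $\alpha(M)=0$.
\end{conjecture}

There is also a stable version. Let $\Bt$ be a simply connected spin $8$-manifold with $\hat A(\Bt)=1$. Stolz proved that if the real Baum--Connes assembly map
\[\mu_\RR\colon KO^\Gamma_\ast(\EG)\rightarrow KO_\ast(C^\ast_r(\Gamma))\]
is injective and $\alpha(M)=0$, then $M\times\Bt^j$ admits a psc metric for some $j$ \cite{Sto95,Sto02}. For finite groups this is due to Rosenberg and Stolz \cite{RS95}.

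The unstable conjecture is false for $\ZZ^4\times\ZZ/3$ in dimension $5$ \cite{Sch98}, and the published positive results need strong restrictions on the finite subgroups. They include the trivial group \cite{Sto92}, finite groups with periodic cohomology \cite{BGS}, dihedral groups and a few other $2$-groups \cite{Mal}, and some torsion-free, Fuchsian and crystallographic groups \cite{JS,DP,DL}. There are results in the non-spin case for abelian groups of odd order \cite{BR,Han}. Our starting point is the work of Hughes \cite{Hug}. He proves the conjecture for a class of groups whose maximal finite subgroups are isolated, have odd order and have periodic cohomology. He points out that it is unclear whether even order can be allowed, and asks about $\PSL_2(\ZZ[\frac1p])$.

We show that in large dimensions no restriction on the finite subgroups is needed. A model for $\EG$ is \emph{finite} if it has finitely many orbits of cells.

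\begin{thm}[Theorem~\ref{thm.main.body}]\label{thm.main}
Let $\Gamma$ be a group with a finite model for $\EG$. There is an integer $N=N(\Gamma)$ such that the following hold for every closed connected manifold $M$ of dimension at least $N$ with fundamental group $\Gamma$.
\begin{enumerate}[label=(\alph*)]
\item If $M$ is spin and $M\times\Bt^j$ admits a psc metric for some $j$, then so does $M$.
\item If $M$ is spin and $\mu_\RR$ is injective, then $M$ admits a psc metric if and only if $\alpha(M)=0$.
\item If $M$ is orientable and its universal cover is not spin, then $M$ admits a psc metric.
\end{enumerate}
\end{thm}

\begin{corollary}[Section~\ref{sec.examples}]\label{cor.examples}
The Unstable GLR Conjecture holds in all but finitely many dimensions for every finite group, every $S$-arithmetic subgroup of a reductive group over a number field, every hyperbolic group, every mapping class group of an orientable surface of finite type, and every $\mathrm{Out}(F_n)$.
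\end{corollary}

Schick's group satisfies the hypotheses of (b), so some bound on the dimension is necessary. Our bound is not explicit. It comes from a finiteness theorem. Write $\Omega_\ast(X)$ for the spin bordism of $X$, and $U_\ast(X)$ for its quotient by the classes of psc manifolds.

\begin{thm}[Theorem~\ref{thm.fg.body}]\label{thm.fg}
Let $G$ be a compact Lie group and $Y$ a finite $G$-CW complex with finite stabilisers. Then $U_\ast(EG\times_GY)$ is a finitely generated module over the spin bordism ring.
\end{thm}

The usual approach to the conjecture is to compute $ko_\ast(B\Gamma)$ and find psc generators for the kernel of $\alpha$. For a general finite $2$-group this computation is not available, and we avoid it. A central element of order $2$ contributes a fibre $\RP^\infty$ to the classifying space. By taking a fibre sum with an explicit psc manifold we replace this fibre by a finite spectrum, without changing the obstruction to psc. The result is again a spin bordism group, so Stolz's theorem on $\HH P^2$-bundles applies to it. At odd primes Milnor fibres of Fermat polynomials play a similar role. Localisation in the style of Quillen \cite{Qui} then reduces the general case to the central one.

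Section~\ref{sec.prelim} contains the background on psc bordism. In Section~\ref{sec.central} we carry out the two geometric constructions. In Section~\ref{sec.fg} we prove Theorem~\ref{thm.fg}. In Section~\ref{sec.GLR} we deduce Theorem~\ref{thm.main} and give examples.

\section{Preliminaries}\label{sec.prelim}
Until Section~\ref{sec.GLR} bordism means spin bordism. We write $Y_{hG}$ for the homotopy orbits of a $G$-space or $G$-spectrum $Y$.

\subsection{Bordism and positive scalar curvature}
The \emph{bordism theorem} \cite{GL,RS95} says that a closed connected spin manifold of dimension $n\geq5$ with fundamental group $\Gamma$ admits a psc metric if and only if its class in $U_n(B\Gamma)$ is zero.

Stolz's group $R_n(X)$ is the bordism group of compact spin $n$-manifolds over $X$ with a psc metric on the boundary \cite{StoR}. A manifold over which the metric extends as a psc metric, with a product collar, represents zero. The kernel of the natural map $\Omega_n(X)\to R_n(X)$ consists of the classes of psc manifolds, so its image is $U_n(X)$. We need one case of Stolz's theorem that $R_n(X)$ depends only on $\pi_1(X)$.

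\begin{lemma}\label{lem.R}
For any space $T$ and $n\geq7$, the projection induces an isomorphism $R_n(T\times\CP^\infty)\to R_n(T)$.
\end{lemma}
\begin{proof}
It suffices to show that $R_n(T)\to R_n(T\times\CP^\infty)$ is onto. Let $(Z,g)$ be a cycle. By the surgery theorem $g$ extends over the handles of index at most $n-3$ relative to $\partial Z$. So we may assume that $Z$ is connected and built from handles of index at most $2$. Take the boundary connected sum with the psc manifold $S^2\times D^{n-2}$, mapped trivially to $T$ and by a generator to $\CP^\infty$. Sliding the other $2$-handles over the new one, we can write the result as $Z_1\natural(S^2\times D^{n-2})$ with $Z_1\to\CP^\infty$ null-homotopic. Surgery on $S^2$ turns the boundary into $\partial Z_1$. This surgery and its reverse have codimension at least $3$, so they induce a bijection of concordance classes \cite{EF}. Hence the boundary metric is concordant to the connected sum of a metric $g_1$ on $\partial Z_1$ with the standard metric, and $[Z,g]=[Z_1,g_1]$.
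\end{proof}

\subsection{Manifolds with fibred faces}
We use a common form of the psc constructions for Baas--Sullivan singularities \cite{Fue,Han} and for fibred singularities \cite{BPR}.

Let $E$ be a compact manifold with faces $\partial_iE$. We say the faces are \emph{fibred} if each $\partial_iE$ is a bundle over a manifold with faces, with compact structure group and with a closed fibre $F_i$ carrying a fixed invariant psc metric $g_i$. We require that any intersection of faces is, compatibly, the fibre product of the corresponding bundles over a common base. A map, bundle or section on $E$ is \emph{basic} if on each face it is pulled back from the base. A metric is \emph{adapted} if it is a product near all faces and corners, and each intersection of faces has a connection metric with fibre $\prod(F_i,t_i^2g_i)$. Adapted metrics and transverse basic sections are constructed by induction from the deepest corner.

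By O'Neill's formula such a connection metric has scalar curvature
\begin{equation}\label{eq.oneill}
\scal(\text{base})+\sum_i\left(t_i^{-2}\scal(g_i)-t_i^2|A_i|^2\right),
\end{equation}
where $A_i$ is independent of the $t_j$. To \emph{shrink the fibres}, attach long collars to the faces and let $t_i$ decrease slowly along the $i$th collar coordinate. By \eqref{eq.oneill} this preserves psc where it held, and it makes the scalar curvature positive near all faces once the $t_i$ are small.

\begin{lemma}\label{lem.rho}
A spin $n$-manifold $E\to X$ with fibred faces determines a class $\rho(E)\in R_n(X)$. It is invariant under bordisms with fibred faces, and is the usual class if $E$ is closed. It vanishes if $E$ has an adapted psc metric. In particular it vanishes in the following cases, where $E_1$ has fibred faces.
\begin{enumerate}[label=(\roman*)]
\item $E$ is a basic bundle over $E_1$ with compact structure group and a closed fibre carrying an invariant psc metric.
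\item $E=(E_1\times\widetilde{L})/A$, where a finite group $A$ acts on $E_1$ preserving its structure, and $\widetilde L$ is an $A$-cover of a closed psc manifold.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose an adapted metric which has psc near the faces. Near a corner it is the product of a psc metric and a flat orthant, so a convex rounding of the corners gives a psc metric on $\partial E$. This defines $\rho(E)$. Any two choices extend to an adapted metric on $E\times[0,1]$, or on a given bordism, and shrinking the fibres shows that they define the same class. In (i) and (ii) take the fibre, respectively $\widetilde L$, to be small.
\end{proof}

\subsection{Connective $K$-homology}\label{sec.ko}
From here until the end of Section~\ref{sec.fg} we fix a prime $p$, and localise all homology theories and $R$-groups at $p$ unless stated otherwise. We use the following results on the orientation $\Omega_\ast(-)\to ko_\ast(-)$.

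\begin{thm}\label{thm.ko}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item \emph{\cite{Sto94}} For $p=2$ the orientation is onto. Its kernel consists of the classes of $\HH P^2$-bundles, with structure group $\mathrm{PSp}(3)$, over singular manifolds.
\item \emph{\cite{KS,Fue}} For $p$ odd, $\Omega_\ast=\ZZ_{(p)}[x_1,x_2,\dots]$, where $\dim x_j=4j$ and $x_j$ is a psc manifold for $j\geq2$. The orientation identifies $ko_\ast(-)$ with bordism with Baas--Sullivan singularities $x_2,x_3,\dots$.
\end{enumerate}
\end{thm}

Both statements pass from spaces to spectra by suspension and colimits. Part (b) holds for any such choice of generators, and we make the following one. For each power $a\geq p^4$ of $p$, let $F_a\subset\CP^a$ be the Fermat hypersurface of degree $2p$. It is spin and simply connected. Its Milnor number $2p(a+1-(2p)^{a-1})$ is divisible by $p$ exactly once, so we may take $x_{(a-1)/2}=F_a$. Its psc metric is specified in Section~\ref{sec.odd}.

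Put $h=\Omega$ for $p=2$ and $h=ko$ for $p$ odd. In both cases $h_\ast(X)$ is a bordism group of manifolds with fibred faces; for odd $p$ the faces are products with the $x_j$. Lemma~\ref{lem.rho} and Theorem~\ref{thm.ko} give an $\Omega_\ast$-linear map
\[\rho\colon ko_\ast(X)\rightarrow R_\ast(X)\]
whose image contains $U_\ast(X)$. The ring $ko_\ast$ is a quotient of $\Omega_\ast$. It is finite over the polynomial ring on the Bott class $\omega\in ko_8$, and hence Noetherian.

\section{Central subgroups}\label{sec.central}
\subsection{A finite replacement for $B\ZZ/p$}\label{sec.W}
Let $\KK=\HH$ if $p=2$ and $\KK=\CC$ if $p$ is odd. Let $J$ be the unit sphere in $\KK$, let $C\leq J$ be the central subgroup of order $p$, and let $\bar J=J/C$. So $\bar J$ is $\SO(3)$ or a circle.

Let $B$ be a space with principal $\bar J$-bundles $Q_1,\dots,Q_r$. A section of $X_i=Q_i\times_{\bar J}(EJ/C)$ amounts to a $\KK$-line bundle $H$ with an isomorphism $S(H)/C\cong Q_i$. Put $X=X_1\times_B\dots\times_BX_r$. For $\bar J$-spectra $W_1,\dots,W_r$ define
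\[B\langle W_1,\dots,W_r\rangle=(Q_1\times_B\dots\times_BQ_r)_+\wedge_{\bar J^r}(W_1\wedge\dots\wedge W_r).\]
With $\Lambda=(EJ/C)_+$ we have $B\langle\Lambda,\dots,\Lambda\rangle=X_+$. We now define a finite $\bar J$-spectrum $W$ to replace $\Lambda$, and describe the cycles for $h_\ast(B\langle W\rangle)$ when $r=1$.

\emph{For $p=2$}, let $W$ be the cofibre of
\[S^3\vee S^{6-\ad}\rightarrow\SO(3)_+,\]
where the maps are the transfer and the transfer twisted by the adjoint representation. A cycle is a spin manifold $E\to B$ with a section of $Q$ and two disjoint faces. Each face is the total space of $Q$ over a manifold $\Sigma\to B$, with its tautological section. For the face of the \emph{first kind} $\Sigma$ is spin, and for that of the \emph{second kind} $T\Sigma-\ad Q$ is spin. The spin structure on the face comes from the canonical trivialisations of $\ad Q$ and of the vertical tangent bundle over $Q$. The fibre $\SO(3)=\RP^3$ has its round metric.

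\emph{For $p$ odd}, let $L_k=S^{2k+1}/C$, a principal $\bar J$-bundle over $\CP^k$. Let $W^k$ be the homotopy pushout of
\[(L_k)_+\leftarrow S^1\wedge\CP^k_+\rightarrow S^1,\]
where the left map is the transfer and the right map collapses $\CP^k$. Put $W=W^{p^4}$. The space $\call=Q\times_{\bar J}L_k$ is a circle bundle over $B\times\CP^k$. We write $\tau Z$ for its pullback to a manifold $Z$, with the pulled back spin structure. Let $P_j$ be $\CP^j$ for $j$ odd and the complex quadric of dimension $j$ for $j$ even. This is a psc spin manifold with a map of degree $1$ or $2$ to $\CP^j$. So the classes
\[\beta_j=(P_j\to\CP^j)\sqcup-(P_j\to\ast),\qquad 1\leq j\leq k,\]
form a basis of $\widetilde\Omega_\ast(\CP^k)$. Therefore $\MSpin\wedge W^k$ is obtained from $\MSpin\wedge(L_k)_+$ by coning off their transfers. A cycle is a spin manifold $E\to\call$ with Baas--Sullivan singularities and $k$ disjoint faces $\tau(\Sigma_j\times\beta_j)$. These are fibred over the $\Sigma_j$, with fibres circle bundles over psc manifolds.

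Now let $r$ be arbitrary, and let each $W_i$ be $\Lambda$ or one of the spectra just defined. By the Pontryagin--Thom construction and the five lemma, $h_\ast(B\langle W_1,\dots,W_r\rangle)$ is the bordism group of manifolds $E\to B$ carrying the above section and faces for every $i$ with $W_i\neq\Lambda$, and a section of $X_i$ for every other $i$. On a face belonging to $i$, the map to $B$ and the data for the other indices are pulled back from the base.

Since $\SO(3)$ and $L_k$ are subspaces of $EJ/C$, every such $E$ maps to $X$. Lemma~\ref{lem.rho} gives
\[\rho\colon ko_\ast(B\langle W_1,\dots,W_r\rangle)\rightarrow R_\ast(X).\]
For $p=2$ we have used Theorem~\ref{thm.ko}(a) and Lemma~\ref{lem.rho}(i) to pass from $h$ to $ko$.

\begin{prop}\label{prop.key}
There is a homomorphism $\Theta\colon h_\ast(X)\to ko_\ast(B\langle W,\dots,W\rangle)$ which commutes with cap products by $\Omega^\ast(B)$ and satisfies $\rho\Theta=\rho$ in degrees at least $8$.
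\end{prop}

It suffices to replace one factor $\Lambda$ by $W$ in $h$-homology, the other factors being $\Lambda$ or $W$. We fix its index $i$ and write $Q=Q_i$. All choices below are basic with respect to the faces already present. The data for the other indices are carried along by pullback.

\subsection{Proof of Proposition~\ref{prop.key} for $p=2$}\label{sec.two}
Let $M$ be a cycle of dimension $n$, and let $H$ be the quaternionic line bundle given by its section of $X_i$. Choose sections $s$ and $s'$ of $H$ such that $s$ and $(s,s')$ are transverse to zero, with zero sets $Z\supset Z'$. Let $\phi\colon[-1,1]\to[0,1]$ equal $1$ near $0$ and vanish near $\pm1$. Then
\[x(z,t)=(t,\phi(t)s'(z))\]
is a transverse section of $\RR\oplus H$ over $Z\times[-1,1]$, with zero set $Z'\times\{0\}$. Define
\[E=\{(z,t,\gamma)\ :\ \gamma\subset\RR\oplus H_z\text{ is a real line orthogonal to }x(z,t)\}.\]
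This $n$-manifold is the transverse zero set of a section of $\gamma^\ast$ on the projective bundle of $\RR\oplus H$. Put $H'=\Hom_\RR(\gamma,H)$. We have
\[TE\oplus\gamma^\ast\oplus\RR\cong TZ\oplus\RR\oplus\Hom_\RR(\gamma,\RR\oplus H),\]
so $TE$ is stably $TZ\oplus H'$. As $H'$ is quaternionic, $E$ is spin. As $S(H')/C=S(H)/C=Q$, the bundle $H'$ defines a section of $X_i$ over $E$, and so a map $E\to X$.

The two faces $t=\pm1$ of $E$ are copies of $S(H|_Z)/C=Q|_Z$. Their spin structures are natural in $(Z,H)$. Up to orientation, each therefore differs from that of the first kind by a class pulled back from $H^1(EJ\times_J\bar J;\FF_2)=\{0,w_1(\gamma)\}$. Twisting by $w_1(\gamma)$ gives the structure of the second kind, for the spin structure on $\ad Q$ defined by $H$. So both are faces of the kinds allowed in Section~\ref{sec.W}.

\begin{lemma}\label{lem.E}
The manifold $E$ has an adapted psc metric.
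\end{lemma}
\begin{proof}
Remove a tubular neighbourhood of $Z'\times\{0\}$ from $Z\times[-1,1]$. Over the rest, $E$ is the $\RP^3$-bundle of $x^\perp$, and a connection metric with small round fibres has psc. Over the tubular neighbourhood, $E$ is the bundle over $Z'$ associated to $\RR\oplus H$ with fibre the $\mathrm{O}(5)$-manifold
\[\Xi=\{(x,\gamma)\in D^5\times\RP^4\ :\ x\perp\gamma\}.\]
The homogeneous space $\partial\Xi=\mathrm{O}(5)/(\mathrm{O}(1)\times\mathrm{O}(3))$ fibres over $S^4$ with fibre $\RP^3$, and over $\RP^4$ with fibre $S^3$. Its normal homogeneous metric has psc and is a connection metric for both fibrations. By \eqref{eq.oneill}, shrinking either family of fibres preserves psc. Now $\Xi$ is a $D^4$-bundle over $\RP^4$, so the metric with small $S^3$-fibres extends over $\Xi$ by torpedo metrics. After adding a long collar, the metric with small $\RP^3$-fibres also extends to an invariant psc metric on $\Xi$.

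Choose the metric on the first piece so that its boundary over $Z'$ has a connection metric with this fibre $\partial\Xi$. Shrink $\partial\Xi$ along a collar, and glue in the $\Xi$-bundle with small fibres.
\end{proof}

The projection $\gamma\to H$ is a section $v$ of $H'$. On the two faces it is the tautological section. It vanishes precisely where $\gamma=\RR\oplus0$, which forces $t=0$. So its zero set is a copy of $Z$. Along this copy $H'=H$, and $v$ is a normal coordinate.

We can therefore remove tubular neighbourhoods of $Z$ from $M$ and from $E$, suitably oriented, and glue along $S(H|_Z)$. Call this fibre sum $M'$. The sections $s$ and $v$ combine to a nowhere vanishing section of the glued line bundle, and hence give a section of $Q$ over $M'$. Thus $M'$ is a cycle in which the $i$th factor is $W$.

Applying the construction to bordisms shows that $M\mapsto M'$ is a well defined homomorphism. It commutes with transverse pullback along maps to $M$, and so with cap products by $\Omega^\ast(B)$. Finally, the trace of the fibre sum is a bordism over $X$, with fibred faces, from $M\sqcup E$ to $M'$. By Lemma~\ref{lem.E} we get $\rho(M')=\rho(M)+\rho(E)=\rho(M)$. \qed

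\subsection{Proof of Proposition~\ref{prop.key} for $p$ odd}\label{sec.odd}
Let $T$ be the fibre product of the $X_j$ with $j\neq i$, so that $X$ is the circle bundle $\call$ over $T\times\CP^\infty$. The cycles for the factors other than the $i$th define a homology theory $h'_\ast$ on spaces over $B$, and these cycles map to $T$. Write $\calw^k_\ast$ for the $h$-homology with $i$th factor $W^k$. The map $\Lambda\to W^\infty$ preserves $\rho$. So it suffices to retract $\calw^\infty_\ast$ onto $\calw^{p^4}_\ast$, preserving $\rho$.

As $W^k$ is a pushout, $\calw^k_n$ is also the bordism group of \emph{triples} $(E,Z,E')$. Here $Z$ is an $h'$-cycle of dimension $n-2$ over $B\times\CP^k$, the manifold $E$ is a null-bordism of $\tau Z$ over $\call$, and $E'$ is a null-bordism of $Z$ over $B$. A cycle $E_0$ as in Section~\ref{sec.W} gives the triple with $Z_0=\bigsqcup\Sigma_j\times\beta_j$ and $E_0'=\bigsqcup\Sigma_j\times P_j\times[0,1]$. Call a triple \emph{positive} if $E$, $Z$ and $E'$ have matching adapted psc metrics, where $\tau Z$ has a connection metric with circles of constant length.

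\begin{lemma}\label{lem.triple}
If $n\geq8$, then $\rho$ vanishes on the class of a positive triple.
\end{lemma}
\begin{proof}
Take a bordism $(\bar E,\bar Z,\bar E')$ from the triple to some $(E_0,Z_0,E_0')$ as above. Shrink the $P_j$ and the fibres of all other faces. Then $\bar Z$ has psc boundary, and the part of $\partial\bar E'$ outside $\bar Z$ has psc. So $[\bar Z]=0$ in $R_{n-1}(T)$, and by Lemma~\ref{lem.R} also in $R_{n-1}(T\times\CP^\infty)$. Taking circle bundles with short fibres gives $[\tau\bar Z]=0$ in $R_n(X)$. The manifold $\bar E$ now shows that $\rho(E_0)=[E]\pm[\tau\bar Z]=0$.
\end{proof}

We will use an observation of B\'erard-Bergery \cite{BB} in the following form. An invariant psc metric $g+w^2\theta^2$ on a circle bundle over a closed $d$-manifold is isotopic, through invariant psc metrics, to one with constant fibre length over a psc base. Indeed, psc is preserved when $w$ is replaced by $\varepsilon w$, and for small $\varepsilon$ it is equivalent to $\scal(g)-2\Delta w/w>0$. The formula for a conformal change shows that this inequality persists along the path $(w^{2t/(d-1)}g,w^{1-t})$, for $0\leq t\leq1$. The isotopy preserves any further symmetries.

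Let $a\geq p^4$ be a power of $p$, and let $f=z_0^{2p}+\dots+z_a^{2p}$. This is a function on $L_a$ of weight $2$ for $\bar J$. Put $\Psi=\{f\in\RR_{\geq0}\}\subset L_a$. Then $\partial\Psi$ is a principal $\bar J$-bundle over $F=F_a$, and $f$ gives an equivariant open book decomposition
\begin{equation}\label{eq.book}
L_a\cong(D^2\times\partial\Psi)\cup(\bar J\times_{\pm1}\Psi).
\end{equation}

\begin{lemma}\label{lem.Fermat}
The page $\Psi$ has a psc metric which is invariant under $\pm1$ and complex conjugation, is a product near $\partial\Psi$, and is $\bar J$-invariant on $\partial\Psi$.
\end{lemma}
\begin{proof}
The interior of $\Psi$ is the quotient by $C$ of $\{f=1\}\subset\CC^{a+1}$. Let $g$ be the induced metric on this hypersurface, put $u=|z|$, and let $d=2a$. The Gauss equation and Chebyshev's sum inequality give
\[-u^2\scal(g)\leq4u^2\frac{\sum|f_{jl}|^2}{\sum|f_j|^2}=4(2p-1)^2\frac{\sum|z_j|^2\sum|z_j|^{4p-4}}{\sum|z_j|^{4p-2}}\leq4(2p-1)^2(a+1).\]
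The hypersurface is minimal, so $u^2\Delta\log u=d-2|\nabla u|^2$. Since $|\nabla u|\leq1$ and $a\geq4p^2$, we get
\begin{align*}
\scal(u^{-2}g)&=u^2\scal(g)+(d-1)\left(2d-(d+2)|\nabla u|^2\right)\\
&\geq(2a-1)(2a-2)-4(2p-1)^2(a+1)>0.
\end{align*}
By scale invariance, the end of $u^{-2}g$ converges smoothly to the cylinder on $\{f=0\}\cap S^{2a+1}$. The induced metric on this link is circle invariant and satisfies the same bound. Far along the end, interpolate equivariantly to the cylinder and truncate.
\end{proof}

Applying B\'erard-Bergery's isotopy to $\partial\Psi$ gives a psc metric on $F$. This is the metric we use on the Baas--Sullivan singularity $F_a$.

\begin{lemma}\label{lem.cell}
Every $h'$-cycle $M$ over $B\times\CP^b$ determines, naturally up to bordism, a positive triple $(E,Z,E')$ for $W^{a+b}$ with $\dim E=\dim M+2a$. The map from $E$ to $B\times\CP^{a+b}$ factors through a map $E\to M\times\CP^a$ which sends $\tau Z$ to a subset of codimension $2$ and has degree $\pm4$.
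\end{lemma}
\begin{proof}
Under the multiplication $\CP^b\times\CP^a\to\CP^{a+b}$, the bundle $\call$ pulls back to $\tau M\times_{\bar J}L_a$. Choose a transverse section of the square of the line bundle associated to $\tau M$. Its zero set $M_1$ is spin. Over the complement $M^\circ$ of a tubular neighbourhood of $M_1$, the section reduces $\tau M$ to a double cover $\widetilde M^\circ$. Define
\[E_1=\big((\tau M\times_{\bar J}\partial\Psi)\times[0,1]\big)\ \cup\ \big(\widetilde M^\circ\times_{\pm1}\Psi\big),\]
glued along the $\partial\Psi$-bundle over $M^\circ\times\{1\}$. The inclusion $\Psi\subset L_a$ maps $E_1$ to $\call$, and the induced map to $M\times\CP^a$ has degree $\pm2$. The page $\Psi$ has a unique spin structure. Since $F$ is spin, the actions of $\bar J$ on $\partial\Psi$ and of $\pm1$ on $\Psi$ lift to it compatibly. So $E_1$ is spin.

One end of $E_1$ is $\tau(M\times F)$. The other is the bundle over $M_1$ associated to $\tau M_1$ with fibre the right hand side of \eqref{eq.book}, that is, $\tau(M_1\times\CP^a)$. Its map to $\call$ collapses $D^2$, and is homotopic to the standard one.

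Give $M\times[0,1]$ a corner along $\partial M^\circ\times\{1\}$. Choose a connection on $\tau M$ for which $\widetilde M^\circ$ is parallel. Take this connection and the metric on the base to be rotationally symmetric in the normal discs of $M_1$. If the base is large enough, the fibre metrics of Lemma~\ref{lem.Fermat} give a psc metric on $E_1$. Its ends are bundles with invariant psc metrics on the fibres $\partial\Psi$ and $L_a$, and the latter is also invariant under conjugation. Shrink these fibres and run B\'erard-Bergery's isotopy along collars. The ends then become circle bundles of constant length over psc products $M\times F$ and $M_1\times\CP^a$.

Let $E$ consist of two copies of $E_1$, so that $Z$ consists of two copies of each of these products. It remains to find $E'$. Since $a$ is odd, conjugation is an orientation reversing isometry of $\CP^a$. So two copies of $M_1\times\CP^a$ bound a psc cylinder over $B$.

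As $F$ is one of our singularities, $M\times F$ bounds the psc manifold $M\times F\times[0,1]$, whose far end is regarded as a face of type $F$. The usual correction is needed if $M$ already has a face $M_2\times F$, because the two product structures on $M_2\times F\times F$ differ by the interchange of factors. To correct this, attach a flat bundle with fibre $M_2\times F\times F$ over a square with a hole, with the interchange as monodromy. This leaves an extra boundary component, the product of $M_2$ and the mapping torus of the interchange. Reflection of the circle shows that the two copies of this component bound a cylinder. All of the added pieces are flat $F\times F$-bundles, so they have psc when $F$ is small.

Each step applies equally to bordisms, so the class of the triple is independent of the choices.
\end{proof}

For $l>p^4$ write $l=a+b$, where $a$ is the largest power of $p$ not exceeding $l$. Put $\beta_0=\ast$. Applying Lemma~\ref{lem.cell} to $M\times\beta_b$ defines
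\[\kappa_l\colon h'_{\ast-2l}(B)\rightarrow\calw^l_\ast.\]
This is a natural transformation of homology theories on spaces over $B$. It commutes with transverse pullback, and so with cap products by $\Omega^\ast(B)$. Over a point we have $W^l/W^{l-1}\simeq S^{2l}$, and the composite of $\kappa_l$ with this quotient is multiplication by $\binom{l}{a}$, up to sign and a power of $2$. This is a unit by Lucas' theorem. Induction on $l$ and on the cells of $B$ now gives an isomorphism
\[\calw^{p^4}_\ast\oplus\bigoplus_{l>p^4}h'_{\ast-2l}(B)\xrightarrow{\ \cong\ }\calw^\infty_\ast.\]
By Lemma~\ref{lem.triple} we have $\rho\kappa_l=0$. So the projection to the first summand is the required retraction. \qed

\section{Finite generation}\label{sec.fg}
\subsection{Two finiteness lemmas}
Let $G$ be a compact Lie group, let $Y$ be a finite $G$-CW complex with finite stabilisers, and let $B=Y_{hG}$. Suppose that $Q_1,\dots,Q_r$ are induced by homomorphisms $G\to\bar J$. Put $\calw=B\langle W,\dots,W\rangle$. Then $\calw=\caly_{hG}$, where $\caly=Y_+\wedge W\wedge\dots\wedge W$ is a genuine $G$-spectrum built from finitely many cells with finite stabilisers. We allow $r=0$.

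\begin{lemma}\label{lem.q}
There is a power $q$ of $p$ such that $\rho(q\cdot ko_\ast(\calw))$ is a finitely generated $ko_\ast$-module.
\end{lemma}
\begin{proof}
We first pass to finite groups. Let $A$ run over the finitely many conjugacy classes of subgroups of stabilisers of $Y$. For any $G$-spectrum $\mathcal Z$, geometric fixed points induce an isomorphism
\begin{equation}\label{eq.rat}
[\caly,\mathcal Z]^G\otimes\QQ\cong\prod_A\pi_0\,\mathrm{Map}(\Phi^A\caly,\Phi^A\mathcal Z_\QQ)^{h(N_G(A)/A)}.
\end{equation}
Indeed, both sides are cohomology theories in $\caly$, and on a cell this is the rational splitting for finite groups \cite[Appendix~A]{GM}.

Let $Z_A$ be the centraliser of $A$ and put $O_A=G\times_{A\times Z_A}EZ_A$. The $A$-fixed set of $O_A$ contains $N_G(A)\times_{A\times Z_A}EZ_A$. This is a finite disjoint union of copies of the rationally acyclic space $EZ_A/(A\cap Z_A)$. Averaging over the copies and using \eqref{eq.rat}, we see that a non-zero multiple of the identity of $\caly$ factors through the projection $\bigvee_A\caly\wedge(O_A)_+\to\caly$. Since $\caly$ is finite, we may replace each $EZ_A$ by a compact free $Z_A$-manifold $E_A$. The homotopy orbits of the $A$th summand are then $(\caly_A)_{hA}$. Here $\caly_A$ is the finite $A$-spectrum obtained by carrying out the construction of Section~\ref{sec.W} over the finite $A$-complex $(Y\times E_A)/Z_A$.

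The rational homotopy category of $A$-spectra is semisimple \cite[Appendix~A]{GM}. So a non-zero multiple of the identity of $\caly_A$ factors through a finite wedge of cells $S^j\wedge(A/A')_+$. By Artin's induction theorem, $|A'|$ is an integral combination of permutation representations with cyclic stabilisers. This identity holds in $ko^0(BA')=KO^0(BA')$, so $|A'|\cdot ko_\ast(BA')$ lies in the sum of the images from the cyclic subgroups. Altogether, for some $q$ the module $q\cdot ko_\ast(\calw)$ lies in the sum of the images of finitely many maps
\[y_\ast\colon ko_{\ast-j}(BA')\rightarrow ko_\ast(\calw),\]
where $A'\leq A$ is now cyclic and $y\in\pi_j^{A'}(\caly_A)$.

Regard $y$ as an equivariant homotopy class of $\MSpin\wedge\caly_A$, with trivial action on $\MSpin$. By the equivariant Pontryagin--Thom theorem \cite{Was,Hau,Kos}, it is represented, up to a unit, by a cycle $E_1$ as in Section~\ref{sec.W} with an action of $A'$. Equivariant transversality holds here because every Thom spectrum involved is that of a bundle with trivial action minus an equivariant bundle. This is the reason for the sign of $\ad$ in the definition of $W$.

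For a closed manifold $L\to BA'$, the class $y_\ast[L]$ is represented by $(E_1\times\widetilde L)/A'$. By Lemma~\ref{lem.rho}(ii), $\rho y_\ast$ vanishes on psc manifolds. The map $\Omega_\ast(BA')\to ko_\ast(BA')$ is onto; for odd $p$ this holds because both Atiyah--Hirzebruch spectral sequences collapse. So the image of $\rho y_\ast$ is a quotient of $U_\ast(BA')$. The Unstable GLR Conjecture holds for finite cyclic groups \cite{BGS}, so $U_n(BA')$ embeds in $KO_n(\RR A')$ for $n\geq5$. Hence $U_\ast(BA')$ is finitely generated, and the lemma follows.
\end{proof}

Let $\fm=(p,ko_{>0})\subset ko_\ast$. For a graded $ko_\ast$-module $L$ let $L^\sharp$ be the graded $\FF_p$-dual of $L/\fm L$. We use the same notation for $\Omega_\ast$-modules. Let $c_1,\dots,c_l\in\Omega^\ast(BG)$ be the symplectic Pontryagin classes, or the Chern classes if $p$ is odd, of a faithful $\KK$-representation of $G$. They act on $ko_\ast(\calw)$ by cap product.

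\begin{lemma}\label{lem.dual}
Let $q$ be a power of $p$ and let $L$ be a $ko_\ast[c_1,\dots,c_l]$-submodule of $ko_\ast(\calw)/q$. Then $L^\sharp$ is finitely generated over $\FF_p[c_1,\dots,c_l]$.
\end{lemma}
\begin{proof}
The module $L$ embeds in $L'=(ko/q)_\ast(\calw)$. We show that $L'$ has a submodule which is finitely generated over $ko_\ast$ and has Artinian quotient. This property passes to subquotients. So $L/\fm L$ is Artinian, which proves the lemma.

For a finite subgroup $A\leq G$ the ring $H^\ast(BA;\FF_p)$ is finite over $\FF_p[c_1,\dots,c_l]$ \cite{Qui}. By induction on cells, $H_\ast(\calw;\FF_p)$ is Artinian. The spectrum $ko/(q,\omega^k)$ has finite total homotopy, so its homology of $\calw$ is Artinian too. This homology contains $L'/\omega^kL'$, which is therefore Artinian for every $k$.

Write $KO_p$ for the $p$-completion of $KO$. By the Atiyah--Segal completion theorem and induction on cells, each $KO_p^n(B)$ is a finitely generated module over the $p$-adic integers. Its skeletal filtration consists of closed subgroups with trivial intersection, so by compactness it eventually lies in $q^2KO_p^n(B)$. By periodicity there is a $j$ such that every $c_i^j$ is divisible by $q^2$ in $KO_p^\ast(B)$. Connective and periodic cohomology of a space agree in degrees at most $0$. So for large $k$ the class $\omega^kc_i^j$ is divisible by $q^2$ in $ko_p^\ast(B)$, and acts as zero on $L'$.

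Thus $L''=\omega^kL'$ is killed by all $c_i^j$. The module $L''/\omega L''$ is a quotient of $L'/\omega L'$, so it is Artinian. It is killed by $q^2$, $\omega$ and the $c_i^j$, so it is finite. By the graded Nakayama lemma $L''$ is finitely generated over $ko_\ast$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.fg}}
\begin{thm}[Theorem~\ref{thm.fg}]\label{thm.fg.body}
Let $G$ be a compact Lie group and $Y$ a finite $G$-CW complex with finite stabilisers. Then, without localisation, $U_\ast(Y_{hG})$ is a finitely generated $ko_\ast$-module.
\end{thm}
\begin{proof}
By Section~\ref{sec.ko}, applied at all primes, $U_\ast(Y_{hG})$ is a subquotient of $ko_\ast(Y_{hG})$. It is finitely generated in each degree. After inverting the orders of the stabilisers, $Y_{hG}$ has the homology of the finite complex $Y/G$, and the result is clear. This leaves finitely many primes. So we localise at a prime $p$, and show that $\rho(ko_\ast(Y_{hG}))$ is finitely generated.

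Embedding $G$ and inducing $Y$, we may assume that $G$ is $\Sp(m)$ if $p=2$ and $\mathrm{U}(m)$ if $p$ is odd. Let $K=J^m\leq G$. The flag bundle $Y_{hK}\to Y_{hG}$ is surjective on $ko$-homology by the Leray--Hirsch theorem, and $Y$ has the homotopy type of a finite $K$-CW complex. So it suffices to treat $X=Y_{hK}$.

We have $\Omega^\ast(BK)=\Omega_\ast[[e_1,\dots,e_m]]$, where the $e_i$ are the Euler classes of the coordinate lines. This ring acts on $D=ko_\ast(X)^\sharp$ through
\[\mathcal A=H^\ast(BK;\FF_p)=\FF_p[e_1,\dots,e_m].\]
By Lemma~\ref{lem.dual} with $r=0$, the $\mathcal A$-module $D$ is finitely generated. Let $\mathcal N\subset D$ be the graded subspace of functionals which vanish on $\ker\rho$. It is dual to $\rho(ko_\ast(X))/\fm$, so we must show that $\mathcal N_n=0$ for large $n$. Note that $\mathcal N$ need not be a submodule.

Choose a graded primary decomposition $0=\bigcap D(\fp)$ in $D$. It has finitely many terms, so it suffices to show for each $\fp$ that $\mathcal N_n\subset D(\fp)$ when $n$ is large.

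Identify the linear forms in $\mathcal A$ with the characters of the central subgroup $C^m\leq K$. Let $V\leq C^m$ be the common kernel of the linear forms in $\fp$. These forms generate the kernel of $\mathcal A\to H^\ast(BV;\FF_p)$, so this kernel lies in $\fp$. If $V=1$, then $D/D(\fp)$ is finite and there is nothing to prove. Otherwise put $X_V=(Y^V)_{hK}$, and consider the restriction
\[\mathrm{res}\colon D\rightarrow h_\ast(X_V)^\sharp.\]

\emph{Step 1: the kernel of $\mathrm{res}$ lies in $D(\fp)$.} Let $A$ be the stabiliser of a cell outside $Y^V$. Choose a non-trivial character $\psi$ of $AV/A$, and an irreducible $\KK$-representation of $K$ whose restriction to $AV$ contains $\psi$. It has a non-zero $A$-fixed vector, so its Euler class vanishes on $BA$. As $V$ is central, it acts on the whole representation through $\psi$. So modulo $\fp$ the Euler class is a power of a linear form which is non-trivial on $V$, and hence it is not in $\fp$. The product of these Euler classes over all cells outside $Y^V$ annihilates $ko_\ast(X,X_V)$, and therefore $\ker(\mathrm{res})$. It acts injectively on $D/D(\fp)$, which proves the claim.

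\emph{Step 2: in large degrees $\mathrm{res}(\mathcal N)$ lies in a module which is finite over characteristic classes of $K/V$.} Reorder the coordinates so that $V$ projects isomorphically onto the first $r$ factors of $C^m$. The first $r$ coordinates give homomorphisms $K/V\to\bar J$, and $K=(K/V)\times_{\bar J^r}J^r$. So $X_V\to B=(Y^V)_{h(K/V)}$ is of the form studied in Section~\ref{sec.central}. Take $\Theta\colon h_\ast(X_V)\to ko_\ast(\calw)$ from Proposition~\ref{prop.key}. Take $q$ and $c_1,\dots,c_l$ as in Lemmas~\ref{lem.q} and~\ref{lem.dual} for the group $K/V$. Put
\[\mathcal K=\Theta^{-1}(q\cdot ko_\ast(\calw)).\]
Since $\rho\Theta=\rho$ in degrees at least $8$, Lemma~\ref{lem.q} shows that $\rho(\mathcal K)$ is finitely generated. So for large $n$ we have $\mathcal K_n\subset\ker\rho+\Omega_{>0}\mathcal K$. It follows that $\mathrm{res}(\mathcal N_n)$ lies in $D_V=(h_\ast(X_V)/\mathcal K)^\sharp$. As $\Theta$ embeds $h_\ast(X_V)/\mathcal K$ in $ko_\ast(\calw)/q$, Lemma~\ref{lem.dual} shows that $D_V$ is finitely generated over $\FF_p[c_1,\dots,c_l]$.

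\emph{Step 3: conclusion.} By Step 1, the image of $\mathrm{res}^{-1}(D_V)$ in $D/D(\fp)$ is a subquotient of $D_V$. So it is finitely generated over $\FF_p[c_1,\dots,c_l]$. The $c_i$ come from $K/V$, so they restrict to zero on $V$ and lie in $\fp$. Hence they act nilpotently on $D/D(\fp)$, and this image is finite. By Step 2 it contains the image of $\mathcal N_n$ for all large $n$. Therefore $\mathcal N_n\subset D(\fp)$ for large $n$.
\end{proof}

\section{The Unstable Gromov--Lawson--Rosenberg Conjecture}\label{sec.GLR}
\subsection{Oriented bordism}
Let $U^{\SO}_\ast(X)$ be the quotient of $\Omega^{\SO}_\ast(X)$ by the classes of psc manifolds.

\begin{prop}\label{prop.SO}
For $G$ and $Y$ as in Theorem~\ref{thm.fg}, we have $U^{\SO}_n(Y_{hG})=0$ for all large $n$.
\end{prop}
\begin{proof}
We repeat the proof with oriented bordism in place of spin bordism and integral homology in place of $ko$. For odd $p$, the analogue of Theorem~\ref{thm.ko}(b) holds with $x_1=\CP^2$ added to the singularities \cite{Fue}. For $p=2$ we must check that $\rho$ vanishes on the kernel of $\Omega^{\SO}_\ast(\calw)\to H_\ast(\calw)$.

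Every oriented bordism class of positive degree has a psc representative \cite{GL}. By Wall \cite{Wal}, $\mathrm{MSO}_{(2)}$ is a wedge of Eilenberg--Mac\,Lane spectra, and all torsion in $\Omega_\ast^{\SO}$ has order $2$. The torsion is spanned by the hypersurfaces dual to $w_1$ in products of complex projective spaces, Dold manifolds, and mapping tori of reflections of Dold manifolds. Such a product is a flat bundle over a torus with psc fibre, and the hypersurface $x$ is its restriction to a subtorus. Cutting along $x$ gives a psc null-bordism of two isometric copies of $x$.

Choose a basis of $\Omega^{\SO}_{>0}$ consisting of psc manifolds of infinite order and such classes $x$. This gives maps $T_j\to\mathrm{MSO}$ from spheres and mod $2$ Moore spectra. Multiplying by a splitting $H\ZZ\to\mathrm{MSO}$ gives a $2$-local equivalence $H\ZZ\wedge(S^0\vee\bigvee T_j)\simeq\mathrm{MSO}$. So the kernel in question is spanned by the images of the groups $\Omega_\ast^{\SO}(\calw\wedge T_j)$. Each class in such an image is either a product with a psc manifold, or the union of a product with $x$ and a product with the psc null-bordism of $2x$. It has an adapted psc metric, as required.

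Lemmas~\ref{lem.R} and~\ref{lem.rho} and Section~\ref{sec.central} now apply unchanged, with spin structures forgotten. The last two paragraphs of the proof of Lemma~\ref{lem.q} are not needed, since $|A'|$ annihilates $\widetilde H_\ast(BA')$. Lemma~\ref{lem.dual} holds since $H_\ast(\calw;\ZZ/q)$ is Artinian. The proof of Theorem~\ref{thm.fg.body} then shows that $U_\ast^{\SO}(Y_{hG})$ is a finitely generated abelian group.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.main}}
\begin{thm}[Theorem~\ref{thm.main}]\label{thm.main.body}
Let $\Gamma$ have a finite model for $\EG$. Then there is an $N$ for which statements (a), (b) and (c) of Theorem~\ref{thm.main} hold.
\end{thm}
\begin{proof}
By L\"uck and Oliver \cite{LO}, there is a Hermitian $\Gamma$-vector bundle over $\EG$ whose fibres are non-zero multiples of the regular representations of the stabilisers. Let $m$ be its rank. The group $\Gamma$ acts freely on the frame bundle. The quotient $Y$ is a finite $\mathrm{U}(m)$-CW complex with finite stabilisers, and $Y_{h\mathrm{U}(m)}\simeq B\Gamma$.

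By Theorem~\ref{thm.fg.body}, $U_\ast(B\Gamma)$ is a finitely generated graded $\ZZ[\omega]$-module. So there is an $N\geq5$ such that $\omega$ is injective on $U_n(B\Gamma)$ for all $n\geq N$. If $M\times\Bt^j$ admits a psc metric, then $\omega^j[M]=0$, and so $[M]=0$. The bordism theorem gives (a). Statement (b) follows from (a) and the theorems of Rosenberg and Stolz quoted in the introduction.

For (c), enlarge $N$ so that $U_n^{\SO}(B\Gamma)=0$ for $n\geq N$, using Proposition~\ref{prop.SO}. The bordism theorem holds with oriented bordism for manifolds whose universal cover is not spin \cite{GL,RS95}, and this gives the result.
\end{proof}

\subsection{Some examples}\label{sec.examples}
We first recall why $\mu_\RR$ is injective when $\Gamma$ is exact. Such a group acts amenably on a compact convex metrisable space $Z$. Higson's argument \cite{Hig} shows that $\mu_\RR$ is injective if the assembly map with coefficients in $C(Z)$ is. The latter is an isomorphism by Tu's theorem \cite{Tu} and Schick's comparison of real and complex assembly maps with coefficients \cite{Sch04}. Corollary~\ref{cor.examples} now follows from the cases below.

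\subsubsection{Finite groups}
Here $\EG$ is a point and $\mu_\RR$ is an isomorphism. So for each finite group the conjecture can fail in only finitely many dimensions.

\subsubsection{Arithmetic groups}
An $S$-arithmetic subgroup of a reductive group over a number field has a finite model for $\EG$ \cite{Ji}, and linear groups are exact \cite{GHW}. This covers $\SL_n(\ZZ)$, the groups $\SL_2(\ZZ[\frac1m])$ and $\PSL_2(\ZZ[\frac1m])$, and all Hilbert modular groups. Cocompact lattices in $\PSL_2(\RR)\times\PSL_2(\QQ_p)$ are covered as well, since they are linear and act geometrically on the product of the hyperbolic plane and a tree. For these lattices and for $\PSL_2(\ZZ[\frac1p])$, the closing question of \cite{Hug} has a positive answer in large dimensions.

\subsubsection{Hyperbolic groups, mapping class groups and $\mathrm{Out}(F_n)$}
These groups have finite models for $\EG$ \cite{Lue,Mis} and are exact \cite{Ada,Ham,BGH}. Parts (a) and (c) of Theorem~\ref{thm.main} make no use of the assembly map. They therefore also apply to every group acting properly and cocompactly by isometries on a $\mathrm{CAT}(0)$ polyhedral complex.

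\medskip
The proof uses the Noetherian property several times and gives no estimate for $N$.

\begin{question}
For a finite group $\Gamma$, can $N(\Gamma)$ be bounded in terms of the largest rank of an elementary abelian subgroup?
\end{question}

\end{document}
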